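# Two-torsion in pencils of cubic fields, and the average rank of elliptic curves with a point of order five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the 2-torsion in the class groups of the cubic fields in a general pencil has average size at most $3/2$ (totally real) or $2$ (complex). We also prove that elliptic curves over $\mathbb Q$ with a rational point of order $5$ have 2-Selmer groups of average size at most $3$, and hence average rank at most $3/2$.

## 1. Introduction

The heuristics of Cohen–Lenstra and Cohen–Martinet [CM] describe the statistics of class groups, and those of Poonen–Rains [PR] do the same for Selmer groups. At the prime $2$, the basic evidence for them is the following pair of results.

**Theorem 1 (Bhargava [B]).** *Order cubic fields by discriminant. The 2-torsion subgroup $\mathrm{Cl}_2(K)$ of the class group has average size $5/4$ over totally real fields and $3/2$ over complex fields.*

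**Theorem 2 (Bhargava–Shankar [BS]).** *Order elliptic curves over $\mathbb Q$ by height. Their 2-Selmer groups have average size $3$.*

Both theorems have been carried over to thinner families. Bhargava, Hanke and Shankar [BHS] found that the averages in Theorem 1 rise to $3/2$ and $2$ for monogenized fields. Bhargava and Ho [BH] treated curves with marked points, including a point of order $2$ or $3$. In these cases the objects to be counted fill out a linear space. Ruth, and Alpöge, Bhargava and Shnidman [ABS], handled families for which they lie on one quadric. By other methods, Koymans, Pagano and Sofos [KPS] and Koymans and Smith [KS] found the order of magnitude of Selmer moments in families where the Galois module stays constant.

What happens in a one-parameter family in which the Galois module varies? The first case to consider is the family of cubic fields defined by $f_0(x)+tf_1(x)$ for $t\in\mathbb Q$. Here the objects to be counted are the solutions of two cubic equations in twelve variables, which is far outside the range of the circle method. In this paper we bound their number by what we expect to be the exact asymptotic.

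Throughout, "the average is at most" refers to a limit superior. We prove upper bounds only. Matching lower bounds would require a tail estimate for non-maximal orders that we have not established.

### 1.1. Class groups in a pencil of cubic fields

A **pencil** is a two-dimensional space $\Pi$ of binary cubic forms over $\mathbb Q$. Let $f_0,f_1$ be a basis of the lattice $\Pi(\mathbb Z)$ of its integral members. We call $\Pi$ **simple** if the quartic form $\mathrm{Disc}(sf_0+tf_1)$ is separable. Equivalently, $f_0/f_1$ is a map of degree three with four distinct branch points.

For primitive $f\in\Pi(\mathbb Z)$, the subscheme $f=0$ of $\mathbb P^1_{\mathbb Z}$ is the spectrum of a cubic ring. We call $f$ **maximal** if this ring is a maximal order. The equations $f_0=f_1=0$ define an ideal $\mathfrak g_f$ in this ring, of norm $|\mathrm{Res}(f_0,f_1)|$.

For an odd prime $p$, let $\rho_p$ be the proportion of maximal $f\in\Pi(\mathbb Z_p)$ for which $\mathfrak g_f$ or $p\mathfrak g_f$ is the square of an ideal. Set $\rho=\prod_{p>2}\rho_p\in[0,1]$. Only primes dividing the resultant contribute.

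**Theorem 3.** *Let $\Pi$ be a simple pencil. Let $K$ run through the fields defined by the irreducible maximal $f\in\Pi(\mathbb Z)$, ordered by the largest absolute value of a coefficient of $f$. Whenever the signature in question occurs:*

*(a) over totally real fields, the average size of $\mathrm{Cl}_2(K)$ is at most $\frac54+\frac14\rho$;*

*(b) over complex fields, it is at most $\frac32+\frac12\rho$;*

*(c) over totally real fields, the average size of the 2-torsion in the narrow class group is at most $2+\frac12\rho$.*

The values $\rho=0$ and $\rho=1$ give the constants for all cubic fields and for monogenized cubic fields, respectively. The extra term comes from a reciprocity law, as it does in [BHS]. Siad and Venkatesh have proposed viewing such terms as the effect of an arithmetic spin structure.

**Corollary 4.** *In every simple pencil, at least half of the totally real fields of Theorem 3 have odd class number. So does a proportion at least $(1-\rho)/2$ of the complex ones.*

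### 1.2. Elliptic curves with a point of order five

Cho and Jeong [CJ] showed, under the generalized Riemann hypothesis, that elliptic curves with prescribed torsion have bounded average analytic rank. For curves with a point of order $5$, the average size of the 5-Selmer group is unbounded, by work of Chan and Verzobio [CV]. We bound their average rank unconditionally by 2-descent.

**Theorem 5.** *Order by height the elliptic curves over $\mathbb Q$ that have a rational point of order $5$. The average size of their 2-Selmer groups is at most $3$, and their average rank is at most $3/2$.*

The constant $3$ is the one predicted in [PR]. The same proof gives the following theorem, which also covers the Hesse pencil.

**Theorem 6.** *Let $E$ be an elliptic curve over $\mathbb Q(t)$ with exactly four geometric singular fibres, each of type $I_n$ with $n$ odd. As $t\in\mathbb Q$ is ordered by height, the average size of $\mathrm{Sel}_2(E_t)$ is at most $3$.*

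### 1.3. Method of proof

In §2 we represent the classes to be counted by symmetric $3\times3$ matrices $M$ of binary linear forms with $\det M\in\Pi$, and we state the main counting theorem.

In §3 we prove the uniformity estimates. Once a $2\times2$ minor of $M$ is fixed, $\det M$ gives a point on a conic. We count these points with a covering by lattices, as in work of Heath-Brown and of Browning and Heath-Brown [BHB]. We then sum over the conics with the sieve of Erdős, Wolke and Nair–Tenenbaum [NT].

The main step is in §4, where we fix the entry $\xi=M_{11}$. The resulting slice turns out to be, on an open set, the quotient of a homogeneous space of the exceptional group $G_2$ by a subgroup $\mathrm{SO}_3$. The number of its integer points is therefore bounded by the integral of a compactly supported function over a closed adelic orbit of $\mathrm{SO}_3$. These orbits become equidistributed as $\xi$ grows. The main term is then evaluated as in [BHS, §4], from the Tamagawa number of $\mathrm{SO}_3$ and the product formula for Hasse invariants.

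In §5 we sum over the slices and deduce Theorems 3, 5 and 6.

## 2. Parametrizations involving pencils and symmetric matrices

In this section we introduce the forms attached to a pencil, describe the orbits that we count, and state the counting theorem. We fix a simple pencil $\Pi$, on which all implied constants may depend.

### 2.1. Forms attached to the pencil

**Notation 2.1.** Let $U_k$ be the space of forms of degree $k$ in $x,y$, and put $U=U_1$. We write $|\cdot|$ for the largest absolute value of a coefficient. For $\ell=\alpha x+\beta y$ put $\ell^\perp=(-\beta,\alpha)$, and put $[\ell,\ell']=\ell(\ell'^\perp)$. For $\xi\in U$ and $Q\in U_2$, define
$$q_\xi=\frac{f_1(\xi^\perp)f_0-f_0(\xi^\perp)f_1}{\xi},\qquad \Delta(\xi)=\operatorname{disc}q_\xi,$$
$$m(Q)=\det(f_0,f_1,xQ,yQ),\qquad F(Q)=m(Q)\operatorname{disc}Q .$$
For $f=\ell_1\ell_2\ell_3\in\Pi$, put $R_Q(f)=-\prod_iQ(\ell_i^\perp)$. This is the resultant of $f$ and $Q$ up to sign. It is a quadratic form on $\Pi$ whose coefficients are cubic in $Q$.

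**Lemma 2.2.**

*(a) The members of $\Pi$ have no common root, and no nonzero member is a cube. The quartic $\Delta$ is separable.*

*(b) We have $q_\xi(\ell^\perp)=q_\ell(\xi^\perp)$. The quadratic form $m$ is nondegenerate, and its zeros are the multiples of the forms $q_\ell$. The quartic $F$ is squarefree.*

*(c) If $Q\ne0$ then $R_Q\neq0$. Moreover $\operatorname{disc}R_Q=m(Q)^2\operatorname{disc}Q$, and $R_{tq_\ell}(f)=c_0t^3f(\ell^\perp)^2$ for a constant $c_0\ne0$.*

**Proof.** A common root or a cube would give $\mathrm{Disc}(sf_0+tf_1)$ a multiple root. The form $\xi q_\xi$ is the member divisible by $\xi$. So the zeros of $\Delta$ are the simple factors of the four singular members, and these are distinct.

The symmetry in (b) is clear. We have $m(Q)=0$ exactly when $Q$ divides a nonzero member. The quadratic map $\ell\mapsto q_\ell$ is injective on $\mathbb P^1$, so its image is a smooth conic. It differs from the conic $\operatorname{disc}Q=0$ because $\Delta\neq0$.

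Up to sign, $R_Q(f)$ is the product of the values of $f$ at the two roots of $Q$. Neither value vanishes identically on $\Pi$. By covariance, the formula for the discriminant may be checked at $Q=xy$. Finally, $R_{q_\ell}(f)$ vanishes only where the irreducible polynomial $f(\ell^\perp)$ does, and we compare degrees. $\square$

Let $S_0$ be a finite set of places containing $\infty$ and the primes up to $7$, outside which Lemma 2.2 holds modulo $p$. We shall enlarge $S_0$ so that a few further constants, depending only on $\Pi$, are units outside it.

### 2.2. Orbits and measures

Let $V$ be the space of symmetric $3\times3$ matrices with entries in $U$. The group $\mathrm{SL}_3$ acts by $g\cdot M=gMg^t$. For a separable cubic $f$ over a field $k$ of characteristic $0$, let $K_f$ be the algebra of its roots. Let $J_f$ be the kernel of the norm $\mathrm{Res}_{K_f/k}\mu_2\to\mu_2$. Then
$$H^1(k,J_f)=\{\delta\in K_f^\times/K_f^{\times2}:N\delta\in k^{\times2}\}\cong K_f^\times/k^\times K_f^{\times2}.$$
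Choose coordinates with $f(1,0)\ne0$, and let $\theta\in K_f$ be the root of $f(x,1)$.

**Lemma 2.3.** *The $\mathrm{SL}_3(k)$-orbits with determinant $f$ correspond to the classes $\delta\in H^1(k,J_f)$, and have stabilizer $J_f(k)$. The orbit of $\delta$ contains the matrix, in a suitable basis of $K_f$, of*
$$w\mapsto\mathrm{Tr}(\lambda w^2),\qquad \lambda=-\delta\,(x-\theta y)/f'(\theta).\tag{1}$$
*If $f$ is irreducible and $Q$ is the upper left $2\times2$ minor of a matrix in this orbit, then $Q(\theta,1)$ represents $\delta$ in $K_f^\times/k^\times K_f^{\times2}$.*

**Proof.** The first part is standard. Over $\bar k$, the kernels of $M$ at the three roots of $f$ diagonalize $M$. So the fibre is a single geometric orbit with stabilizer $J_f$, and $H^1(k,\mathrm{SL}_3)$ is trivial. The determinant of (1) is $f$ times a square.

In diagonal coordinates $M=\mathrm{diag}(\ell_1,\ell_2,\ell_3)$. The minor is then a $k^\times$-multiple of $\ell_2\ell_3w_1^2+\ell_1\ell_3w_2^2+\ell_1\ell_2w_3^2$, where the $w_i$ are the conjugates of a nonzero element of $K_f$. Evaluating at $\theta$ gives the last claim. $\square$

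The same computation, applied to a general matrix in the orbit, shows that $\delta$ does not depend on the choice of coordinates.

Let $V_\Pi=\{M:\det M\in\Pi\setminus0\}$. Thus $V_\Pi(\mathbb Z_p)$ consists of the integral $M$ whose determinant is a primitive element of $\Pi(\mathbb Z_p)$. We give $V_\Pi$ the Leray measure $dM$ attached to the map $V\to U_3/\Pi$ and to integral bases.

The Jacobian formula of [BS, §3], in the form given in [BHS, §3.5], yields
$$\int_{V_\Pi(\mathbb Q_v)}\phi\,dM=\int_{\Pi(\mathbb Q_v)}\frac1{|J_f(\mathbb Q_v)|}\sum_{\delta}\int_{\mathrm{SL}_3(\mathbb Q_v)}\phi(g\cdot M_\delta)\,dg\,df .\tag{2}$$
Here $M_\delta$ represents $\delta$. The measure $dg$ comes from a rational invariant form, which is primitive outside $S_0$.

**Lemma 2.4.**

*(a) Over $\mathbb Q$, and over $\mathbb F_p$ for $p\notin S_0$, the variety $V_\Pi$ is smooth and every orbit meets the set $\Delta(M_{11})\neq0$.*

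*(b) The volume of $V_\Pi(\mathbb Z_p)$ is $1+O(p^{-2})$.*

*(c) For every compact $\Omega\subset\Pi(\mathbb Q_v)\setminus0$, some compact subset of $V_\Pi(\mathbb Q_v)$ meets all orbits with separable determinant in $\Omega$.*

**Proof.** (a) The image of the differential of $\det$ is spanned by the multiples of the $2\times2$ minors. These minors are not all proportional, since $\det M$ is not a cube. So the image is $U_3$ or $\ell U_2$, and both are transverse to $\Pi$.

Suppose that $\Delta(vMv^t)$, a form of degree $8$ in $v$, vanished identically. Then $M$ would vanish at a point of $\mathbb P^1$, and $\det M$ would be a cube.

(b) Fix $f\neq0$ modulo $p$. The matrices with determinant $f$ and corank one at each root form one geometric orbit with finite stabilizer. By Lang's theorem there are $|\mathrm{SL}_3(\mathbb F_p)|$ of them. Other matrices occur only for the $O(p)$ singular $f$, and there are $O(p^7)$ for each such $f$.

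(c) There are finitely many possibilities for $K_f$, and we fix a basis of each. Every orbit then contains a form $\mathrm{Tr}(\lambda w^2)$ for which $N\lambda$ is a fixed multiple of $f$. The product of the sizes of the three conjugates of $\lambda$ is $\asymp1$. Multiplying $\lambda$ by the square of an element of norm one makes each size $\asymp1$. $\square$

### 2.3. The main counting theorem

**Definition 2.5.** Let $M=\mathrm{Tr}(\lambda w^2)\in V_\Pi(\mathbb Q_v)$ have separable determinant $f$, and let $g\in\Pi$ be independent of $f$. The similarity class of the ternary form $\mathrm{Tr}(g(\lambda^\perp)w^2)$ depends only on the orbit of $M$. The **sign** $\epsilon_v(M)$ is $1$ if this form is isotropic, and $-1$ otherwise.

**Definition 2.6.** A **Selmer structure** on $\Pi$ consists of:

- a compact set $\Omega_\infty\subset\Pi(\mathbb R)\setminus0$ whose boundary has measure zero;
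- for each $p$, an open and closed set $\Omega_p$ of primitive elements of $\Pi(\mathbb Z_p)$;
- subgroups $\mathcal L_v(f)\subset H^1(\mathbb Q_v,J_f)$, locally constant in the separable $f\in\Omega_v$.

For all but finitely many $p$, every class in every $\mathcal L_p(f)$ is required to have a representative in $V_\Pi(\mathbb Z_p)$. We write $\mathrm{Sel}(f)$ for the group of global classes that lie in $\mathcal L_v(f)$ for all $v$. We put
$$\mu_v=\int_{\Omega_v}\frac{|\mathcal L_v(f)|}{|J_f(\mathbb Q_v)|}\,df,\qquad \mu_v^\epsilon=\int_{\Omega_v}\frac{\sum_{\delta\in\mathcal L_v(f)}\epsilon_v(M_\delta)}{|J_f(\mathbb Q_v)|}\,df .$$

**Theorem 2.7.** *Let $f$ run through the irreducible forms in $\Pi(\mathbb Z)\cap T^3\Omega_\infty$ that lie in every $\Omega_p$. Then*
$$\limsup_{T\to\infty}\ T^{-6}\sum_f\bigl(|\mathrm{Sel}(f)|-1\bigr)\ \le\ \liminf_{K\to\infty}\Bigl(\mu_\infty\prod_{p\le K}\mu_p+\mu^\epsilon_\infty\prod_{p\le K}\mu_p^\epsilon\Bigr).$$

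## 3. Uniformity estimates

In this section we fix a finite set $S\supset S_0$, a positive integer $n_0$ whose prime factors lie in $S$, and a number $B\geq1$. Implied constants may depend on these.

A **pair** $(f,\delta)$ consists of a primitive irreducible $f\in\Pi(\mathbb Z)$ with $|f|\le BT^3$ and a nontrivial class $\delta\in H^1(\mathbb Q,J_f)$. A **representative** of the pair is a matrix $M\in n_0^{-1}V(\mathbb Z)$ in the corresponding orbit. We write $P$ for the upper left $2\times2$ block of $n_0M$, and
$$Q=\det P=dQ_0,\qquad d\ge1,\quad Q_0\text{ primitive}.$$
By Lemma 2.3, $f$ and $Q_0$ determine $\delta$. Since $\delta$ is nontrivial, $\operatorname{disc}Q\ne0$.

We prove the following two estimates.

**Proposition 3.1.** *There is $c>0$ such that, for $0<\kappa<1$, the number of pairs having a representative with $|Q|\le BT^2$ and $|F(Q_0)|\le\kappa T^8$ is $O(\kappa^cT^6)+o(T^6)$.*

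**Proposition 3.2.** *Let $\mathcal B\subset U(\mathbb Z)$ be a finite set on which $\Delta\neq0$. The number of pairs having a representative with $|M|\le BT$, $|F(Q_0)|>\kappa T^8$ and $P_{11}\in\mathcal B$ is $O_\kappa(T^5|\mathcal B|^{1/2})$.*

### 3.1. The number of pairs with a given minor

Let $\Theta(M)$ be the determinant of the coefficient matrix of the three binary quadratic forms in the last column of $\mathrm{adj}\,M$.

**Lemma 3.3.** *For every representative, $R_Q(f)=(n_0^3\Theta(M))^2$. Moreover, let $p\notin S$.*

*(a) If $p\nmid\operatorname{disc}Q$, then $f$ has even valuation at both roots of $Q$, taken as primitive vectors over $\mathbb Z_p^{\rm ur}$. If also $p\,\|\,m(Q)$, then $p\nmid R_Q(f)$.*

*(b) If $p\,\|\operatorname{disc}Q$, then $\Theta(M)$ is congruent modulo $p$ to a linear form in $f$ that depends only on $P$.*

**Proof.** In the coordinates used for Lemma 2.3, $\Theta=\pm w_1w_2w_3\prod_{i<j}[\ell_i,\ell_j]$. This gives the identity.

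(a) Let $\sigma=(M_{13},M_{23})$. Modulo $Q$, the form $f$ is a unit times $\sigma\,\mathrm{adj}(P)\,\sigma^t$. At a root of $Q$, the matrix $\mathrm{adj}(P)$ has rank one. It is nonzero modulo $p$, because the root is simple modulo $p$. So the value of $f$ there is a unit times a square.

Now suppose that $p\,\|\,m(Q)$. Evaluation at the two roots gives two linear forms on $\Pi$, each nonzero modulo $p$, whose determinant has valuation one. If $p$ divides one value of $f$, then it divides both. Hence $p^2$ divides both, and $f$ is imprimitive.

(b) Modulo $p$, the form $Q$ has a double root. The matrix $P$ does not vanish there, for otherwise $p^2\mid\operatorname{disc}Q$. After changes of variables depending only on $P$, the upper left block of $M$ is congruent to
$$\begin{pmatrix}\alpha x+\beta y&\gamma y\\ \gamma y&0\end{pmatrix}.$$
Expanding the two determinants gives $\Theta(M)\equiv\gamma^3f(1,0)$. $\square$

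Suppose that $F(Q_0)\neq0$. Call $p$ **ordinary** if $p\notin S$, $p\nmid d$ and $p\,\|\,F(Q_0)$. Modulo an ordinary prime, $R_Q$ is a unit $r$ times the square of a nonzero linear form. We put
$$\chi_p(Q)=\Bigl(\frac rp\Bigr),\qquad w_p=1+\chi_p(Q).$$
For all other primes we put $w_p=(1+v_p(F(Q_0)))^2$.

**Lemma 3.4.** *If $F(Q_0)\ne0$, the number of pairs having a representative with minor $Q$ is*
$$\ll\log\Bigl(2+\frac{|Q_0|^4}{|F(Q_0)|}\Bigr)\Bigl(1+\frac{T^9d^{1/2}}{|Q_0|^{9/2}}\Bigr)^{3/8}\prod_pw_p .$$
*If $P$ is prescribed, then $w_p$ may be replaced by $1$ at the ordinary primes dividing $\operatorname{disc}Q$.*

**Proof.** Let $R=R_{Q_0}$, let $D=\operatorname{disc}R$, and let $d'$ be the squarefree part of $d$. By Lemma 2.2(c), $|R|\asymp|Q_0|^3$, and the content of $R$ is bounded and supported in $S_0$. Each pair gives an integer point $(f,u)$ on the conic $u^2=d'R(f)$.

At each place, choose a basis of $\Pi$ in which $R=rs^2+r'st+r''t^2$ and $r$ is as large as possible up to a bounded factor. With $l=2rs+r't$, the equation becomes
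$$4ru^2-d'l^2=-d'Dt^2 .$$

Let $p\notin S$ and $v=v_p(D)$. The form on the left has discriminant of valuation at most one. Its zeros modulo $p^v$ therefore form at most $v+1$ lattices of index at least $p^v$. The same holds for $p\in S$ up to bounded factors.

At an ordinary prime we have $p\nmid u$. This is Lemma 3.3(a) if $p\mid m(Q)$, and it follows from the primitivity of $f$ if $v=1$. So $1+\chi_p(Q)$ lattices suffice. When $P$ is prescribed and $v=1$, the congruence in Lemma 3.3(b) gives a single lattice. In total we have $O(\prod w_p)$ lattices in $\mathbb Z^3$, each of index $\gg|D|$.

Over $\mathbb R$ we have $|t|\ll T^3$, $|l|\ll|R|T^3$ and $|4ru^2-d'l^2|\ll d'|D|T^6$. Cut this region dyadically along the asymptotes, if there are any. It is then covered by $O(\log(2+|R|^2/|D|))$ symmetric convex bodies, each of volume $\ll T^9d^{1/2}|D||R|^{-3/2}$.

By [HB, Theorem 3], a smooth conic has $O_\varepsilon((B_1B_2B_3)^{1/3+\varepsilon})$ primitive integer points in a box with sides $B_i\ge1$, uniformly in the conic. We apply this in a Minkowski-reduced basis for each lattice and body. If the body meets the lattice only in a plane, it contains at most two points of the conic. The lemma follows. $\square$

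### 3.2. A sieve lemma

We need the bound of [NT] for weights that depend on residue classes. Weights of a similar kind occur in [KPS].

**Lemma 3.5.** *Fix $k$ and $C$. Let $\Phi$ be a nonzero integer polynomial in $k$ variables, of degree and content at most $C$. For each $p$, let $w_p\ge0$ be a function on $\mathbb Z_p^k$. Suppose that on the set $v_p(\Phi)=v$, the function $w_p$ is defined modulo $p^{v+1}$, is at most $(v+1)^C$, and equals $1$ if $v=0$. If $|\Phi|\le CL^C$ on a cube of side $L\geq1$, then*
$$\sum_{\substack{n\ \text{in the cube}\\ \Phi(n)\ne0}}\ \prod_pw_p(n)\ \ll\ L^k\mathcal W,\qquad \mathcal W=\prod_p\max\Bigl(1,\int w_p\Bigr).$$

**Proof.** The measure $\nu_p(v)$ of the set $p^v\mid\Phi$ is $\ll\min(p^{-1},p^{-cv})$ for $v\geq1$ and some $c>0$. Take $y\le L^{1/8}$ and a residue class to a modulus $e\le L^{1/2}$. By Selberg's sieve, the number of points in this class at which $\Phi$ has no prime factor $p<y$ with $p\nmid e$ is
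$$\ll(L/e)^k\prod_{p<y,\ p\nmid e}(1-\nu_p(1)).\tag{3}$$

List the prime powers exactly dividing $\Phi(n)$ in increasing order of the prime. Let $a$ be the longest initial product that is less than $L^{1/8}$. Let $q$ be the next prime, with $q=\infty$ if there is none.

If $q\ge L^{1/8}$, the primes $p\ge q$ contribute a bounded factor. We apply (3) with $e=a\,\mathrm{rad}(a)$ and $y=L^{1/8}$. Summing over $a$ and the residue classes gives $O(L^k\mathcal W)$.

Now fix $q<L^{1/8}$. The primes $p\ge q$ contribute at most $\exp(C'\log L/\log q)$, and also at most $O_\varepsilon(L^\varepsilon)$. Let $j\geq1$ be least with $aq^j\ge L^{1/8}$, so that $q^j\mid\Phi(n)$. We apply (3) with $e=a\,\mathrm{rad}(a)q^j$ and $y=q$. We also insert the factor $(aq^jL^{-1/8})^\sigma\ge1$, where
$$\sigma=\min\bigl(c/2,\ 8(C'+1)/\log q\bigr).$$
The sum of the weights at the primes below $q$ is then
$$\ll L^{k-\sigma/8}\sum_j\nu_q(j)q^{j\sigma}\prod_{p<q}\Bigl(\int w_p+O\bigl(\tfrac{\sigma\log p}p\bigr)\Bigr)\ll L^{k-\sigma/8}\,\mathcal W/q .$$
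The finitely many $q$ with $\sigma=c/2$ contribute $O(L^k\mathcal W)$. So do the others, because $\sum_{q<L}q^{-1}\exp(-\log L/\log q)\ll1$. $\square$

### 3.3. Proofs of Propositions 3.1 and 3.2

**Proof of Proposition 3.1.** Suppose first that $m(Q_0)=0$. Then $f_*=\ell Q_0$ is a primitive member of $\Pi(\mathbb Z)$ for some primitive $\ell$. With $h=|\ell|$, we have $|Q_0|\asymp h^2$, $|f_*|\asymp h^3$ and $d\ll T^2/h^2$.

Let $n$ be the determinant of $(f_*,f)$ in $\Pi(\mathbb Z)$, so that $0<|n|\ll T^3h^3$. For $p\notin S$, the values of $f$ at the roots of $Q_0$ have valuation $v_p(n)$. By Lemma 3.3(a), the squarefree part of $n$ divides $d\operatorname{disc}(Q_0)\prod_{p\in S}p$. Allowing all $d\ll T^2/h^2$, this leaves
$$\ll T^\varepsilon(T^3h^3\cdot T^2/h^2)^{1/2}$$
values of $n$. Each arises from $O(T^3/h^3)$ forms $f$. Summing over $\ell$ gives $O(T^{11/2+\varepsilon})$ pairs.

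Now suppose that $F(Q_0)\neq0$, and fix $d$. Let $p\notin S$ with $p\nmid d$. Multiplying $Q_0$ by a quadratic nonresidue changes the sign of $\chi_p$. The set $p^2\mid F$ has measure $O(p^{-2})$. Hence $\int w_p=1+O(p^{-2})$, and so $\mathcal W\ll d^\varepsilon$.

Consider a dyadic range $|Q_0|\asymp L$. For $L^{-1/2}\le\tau\le1$, the set $|F|\le\tau L^4$ is covered by cubes of side $\tau L$ and total volume $O(\tau^{c_1}L^3)$, for some $c_1>0$. We apply Lemma 3.5 to these cubes and sum dyadically over $\tau$, which absorbs the logarithm in Lemma 3.4.

Put $\beta=T^2/L$, so that $d\ll\beta$. For some $c_2>0$, the range contributes
$$\ll\sum_{d\ll\beta}d^{\varepsilon}L^3(\beta^{9/2}d^{1/2})^{3/8}\bigl(\min(1,\kappa\beta^4)^{c_2}+L^{-c_2}\bigr)\ll T^6\beta^{-1/16}\bigl(\min(1,\kappa\beta^4)^{c_2}+L^{-c_2}\bigr).$$
Summing over dyadic $\beta\gg1$ completes the proof. $\square$

**Proof of Proposition 3.2.** Here $d\ll_\kappa1$ and $|Q_0|\asymp_\kappa T^2$. So each block $P$ accounts for $O_\kappa(\prod w_p)$ pairs, with the improved weights of Lemma 3.4.

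Fix $\xi=P_{11}$, with content $g$. We apply Lemma 3.5 to $F(\xi P_{22}-P_{12}^2)/g$, viewed as a polynomial in the four coefficients of $P_{12}$ and $P_{22}$. Its content is bounded. Indeed, $m(P_{12}^2)$ is a fixed nonzero form, and
$$\operatorname{disc}Q=[\xi,P_{22}]^2\pm4[\xi,P_{12}][P_{22},P_{12}].$$
At the primes dividing $\Delta(\xi)$, and at the primes $p\ll_\kappa1$, we use the crude weight. This costs a factor $\tau(g)^2$, where $\tau$ is the divisor function, and gives means $1+O(1/p)$.

At any other prime, $Q$ takes a given value modulo $p$ with probability $p^{-3}\bigl(1+\bigl(\frac{-Q(\xi^\perp)}p\bigr)\bigr)$. The map $(P_{12},P_{22})\mapsto Q$ is smooth where $Q(\xi^\perp)\neq0$, so $p^2\mid F(Q)$ has probability $O(p^{-2})$. By Lemma 2.2,
$$\int w_p=1+p^{-3}\sum_{\ell\in\mathbb P^1(\mathbb F_p)}\sum_{t\ne0}\Bigl(1+\Bigl(\frac{-tq_\xi(\ell^\perp)}p\Bigr)\Bigr)\Bigl(\frac{c_0t}p\Bigr)+O(p^{-2}).$$
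The double sum vanishes, because $q_\xi$ is separable modulo $p$. Thus $\xi$ accounts for
$$\ll_\kappa T^4\tau(g)^2\prod_{p\mid\Delta(\xi)}\bigl(1+O(1/p)\bigr)$$
pairs. The factor multiplying $T^4$ has bounded mean square over $|\xi|\ll T$; for the product over $p$, this follows from Lemma 3.5. We conclude by the Cauchy–Schwarz inequality. $\square$

## 4. The number of matrices with a given corner entry

Let $N\subset\mathrm{SL}_3$ be the two-dimensional unipotent group that adds multiples of the first basis vector to the other two. Let $\mathcal Z$ be the quotient by $N$ of $\{M\in V_\Pi:\Delta(M_{11})\neq0\}$, with the quotient measure. For $i,j\in\{1,2\}$, put
$$\xi=M_{11},\qquad z_i=M_{1,i+1}(\xi^\perp),\qquad \mathbf Q_{ij}=\xi M_{i+1,j+1}-M_{1,i+1}M_{1,j+1}.$$
Write $Z=(z_iz_j)$. Since $\det\mathbf Q=\xi\det M$, these functions identify the fibre $\mathcal Z_\xi$ with the variety
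$$\mathbf Q(\xi^\perp)=-Z,\qquad\det\mathbf Q\in\xi\Pi\setminus0 .$$
A point of $\mathcal Z$ is **integral at $p$** if it comes from $V_\Pi(\mathbb Z_p)$. We write $\zeta\mapsto\zeta/T$ for the map induced by $M\mapsto M/T$. It divides the measure on a fibre by $T^4$.

In §4.1 we attach an $S_3$-torsor to $\xi$. Given a finite set $S\supset S_0$, we call an $S$-integral $\xi$ **good** if this torsor is connected and $p^2\nmid\Delta(\xi)$ for all $p\notin S$. This section is devoted to the following theorem.

**Theorem 4.1.** *For $v\in S$, let $\phi_v\ge0$ be a continuous, compactly supported function on $\mathcal Z(\mathbb Q_v)$, locally constant if $v$ is finite. Let $\zeta$ run through the points of $\mathcal Z_\xi(\mathbb Q)$ that are integral outside $S$ and have separable determinant. Then, uniformly for good $\xi$, as $T\to\infty$,*
$$\sum_\zeta\phi_\infty(\zeta/T)\prod_{p\in S}\phi_p(\zeta)\le T^4\prod_{\substack{p\mid\Delta(\xi)\\p\notin S}}\Bigl(1+\frac1p\Bigr)\Bigl(\prod_{v\in S}\int\phi_v+\prod_{v\in S}\int\epsilon_v\phi_v+o(1)\Bigr).$$
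*The integrals are taken over $\mathcal Z_{\xi/T}(\mathbb R)$ and over $\mathcal Z_\xi(\mathbb Q_p)$.*

### 4.1. A normal form for the slice

A **normal form** at $\xi$ is a triple $(a,b,e)$ of binary quadratic forms over the algebraic closure such that $a,b$ is a basis of $\xi U$, $e(\xi^\perp)=1$, and
$$ab\equiv a^2-be\equiv b^2-ae\equiv0\pmod{\xi\Pi}.$$

**Lemma 4.2.** *If $\Delta(\xi)\ne0$, the normal forms are a torsor under the group $S_3$ generated by $(a,b)\mapsto(\omega a,\omega^2b)$ and $(a,b)\mapsto(b,a)$, where $\omega^3=1$. If $p\notin S_0$ and $p\nmid\Delta(\xi)$, they are bases of $U_2(\mathbb Z_p^{\rm ur})$. The torsor is connected for all $\xi$ outside a set of density zero.*

**Proof.** Write $q_\xi=\ell_1\ell_2$. Since $U_3=\Pi+\xi U_2$, the forms $\xi\ell_1^2$ and $\xi\ell_2^2$ are a basis of $U_3/\Pi$. There is a unique $e$ with $e(\xi^\perp)=1$ such that
$$e\ell_1\equiv l_1\xi\ell_2^2,\qquad e\ell_2\equiv l_2\xi\ell_1^2\pmod\Pi$$
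for some scalars $l_1,l_2$. If $l_i=0$, then $\ell_i$ divides two independent members of $\Pi$, which is impossible.

Up to interchanging $a$ and $b$, the normal forms are therefore $(\alpha_1\xi\ell_1,\alpha_2\xi\ell_2,e)$, where $\alpha_1^2=l_2\alpha_2$ and $\alpha_2^2=l_1\alpha_1$. There are three nonzero solutions, and they satisfy $(\alpha_1/\alpha_2)^3=l_2/l_1$. The same argument works over $\mathbb Z_p^{\rm ur}$.

For the last claim, let $\xi$ be generic. Evaluating the member $e\ell_2-l_2\xi\ell_1^2$ at $\ell_2^\perp$ and at $\xi^\perp$, and doing likewise for $l_1$, gives
$$l_2/l_1=f_0(\ell_2^\perp)/f_0(\ell_1^\perp).$$
The roots $x_1,x_2$ of $\ell_1,\ell_2$ are functions of degree two on the genus one curve $u^2=\Delta(\xi)$, and together they generate its function field. The divisor of $f_0(x_2,1)/f_0(x_1,1)$ is three times the difference of their polar divisors. If this function were a cube over $\bar{\mathbb Q}$, the polar divisors would be linearly equivalent. Then $x_2$ would be a Möbius function of $x_1$, which is impossible. So the generic torsor is geometrically connected, and Hilbert's irreducibility theorem applies. $\square$

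For symmetric $2\times2$ matrices, put $D(X,Y)=X_{11}Y_{22}-2X_{12}Y_{12}+X_{22}Y_{11}$. Given a normal form, write $\mathbf Q=aX+bY-eZ$. The condition $\det\mathbf Q\in\xi\Pi$ becomes
$$\det X=D(Z,Y),\qquad\det Y=D(Z,X).\tag{4}$$
These equations involve neither $\Pi$ nor $\xi$. Let $\mathcal X$ be the variety of solutions $(z,X,Y)$ of (4) with $(\det X,\det Y,D(X,Y))\ne0$. The normal form identifies $\mathcal Z_\xi$ with an open subset of $\mathcal X$.

### 4.2. The slice as a quotient of a homogeneous space of $G_2$

Let $C$ be three-space with its dot and cross products. In Zorn's model, the split octonions of trace zero form the space $W$ of triples $u=(z,\mathbf x,\mathbf y)$ with $\mathbf x,\mathbf y\in C$. It carries the quadratic form $z^2+\mathbf x\cdot\mathbf y$ and the product
$$u\times u'=\bigl(\tfrac12(\mathbf x\cdot\mathbf y'-\mathbf x'\cdot\mathbf y),\ \ z\mathbf x'-z'\mathbf x+\mathbf y\times\mathbf y',\ \ z'\mathbf y-z\mathbf y'-\mathbf x\times\mathbf x'\bigr).$$
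Its automorphism group $G$ has type $G_2$.

Let $\mathcal Y$ be the variety of pairs $(u_1,u_2)$ that span a totally isotropic plane and satisfy $u_1\times u_2=0$. It is the quotient of $G$ by the five-dimensional unipotent radical of a maximal parabolic subgroup. Thus
$$|\mathcal Y(\mathbb F_p)|=p^9(1-p^{-2})(1-p^{-6}),$$
and $\mathcal Y$ has an invariant volume form. Scaling $W$ by $t$ multiplies this form by $t^6$.

The group $H=\mathrm{SO}(C)$ lies in $G$. Define an $H$-invariant map $\varpi$ on $\mathcal Y$ by
$$z=(z_1,z_2),\qquad X=(\mathbf x_i\cdot\mathbf x_j),\qquad Y=(\mathbf y_i\cdot\mathbf y_j).$$
On $\mathcal Y$ we have
$$\mathbf x_i\cdot\mathbf y_j=-Z_{ij},\qquad\mathbf x_1\times\mathbf x_2=z_2\mathbf y_1-z_1\mathbf y_2,\qquad\mathbf y_1\times\mathbf y_2=z_2\mathbf x_1-z_1\mathbf x_2 .\tag{5}$$
Taking squared lengths in the last two equations gives (4).

**Proposition 4.3.** *The map $\varpi^{-1}(\mathcal X)\to\mathcal X$ is an $H$-torsor. The product of the invariant form on $H$ and the Leray form of (4) is a $G$-invariant form on $\mathcal Y$.*

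**Proof.** The group $\mathrm{SL}_2$ acts on pairs. It preserves both the invariant form on $\mathcal Y$ and the Leray form. So if $z\ne0$, we may take $z=(0,1)$.

By (5), the vectors $\mathbf x_1,\mathbf x_2$ are then an arbitrary independent pair, and $\mathbf y_1=\mathbf x_1\times\mathbf x_2$. The vector $\mathbf y_2$ lies on the line given by $\mathbf x_1\cdot\mathbf y_2=0$ and $\mathbf x_2\cdot\mathbf y_2=-1$. Let $t$ be a parameter on this line in the direction $\mathbf y_1$.

At a point of $\mathcal X$ with $z=(0,1)$, equations (4) force $\det X\neq0$ or $\det Y\ne0$. By symmetry, assume the former. Then $X$ determines a single free $H$-orbit of pairs $(\mathbf x_1,\mathbf x_2)$. The entry $Y_{12}$ determines $t$, and (4) determines $Y_{11}$ and $Y_{22}$.

If $z=0$, we may take $X=\mathrm{diag}(X_{11},0)$ and $Y=\mathrm{diag}(0,Y_{22})$ with $X_{11}Y_{22}\neq0$. The fibre is given by $\mathbf x_2=\mathbf y_1=0$ and $\mathbf x_1\perp\mathbf y_2$, and is again one free orbit.

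The variety $\mathcal X$ is smooth at all these points, and $\varpi$ is affine over it. By Luna's slice theorem and Zariski's main theorem, $\varpi$ is a torsor over $\mathcal X$.

The subgroup $\mathrm{SL}_3\subset G$ acts transitively on the fibre $z=(0,1)$. So the invariant form on $\mathcal Y$ induces there a multiple of $d\mathbf x_1\,d\mathbf x_2\,dt$. Up to a constant, this equals $dh\,dX\,dY_{12}/\det X$. Finally, $dX\,dY_{12}/\det X$ is the Leray form obtained by solving (4) for $Y_{11}$ and $Y_{22}$. $\square$

**Construction 4.4.** The action of $S_3$ on $\mathcal X$ lifts to $W$ through the maps $(z,\omega\mathbf x,\omega^2\mathbf y)$ and $(z,\mathbf y,\mathbf x)$. These maps lie in $\pm G$ and commute with $H$.

Let $\xi$ be defined over a field $k$ of characteristic $0$, and let $C$ now be any ternary quadratic space of determinant $1$ over $k$. We twist $(W,G,H,\mathcal Y)$ by the torsor of normal forms and by the class of $C$ in $H^1(k,\mathrm{SO}_3)$. This gives objects $W_C,G_C,H_C,\mathcal Y_C$ over $k$, and an open subset of $\mathcal Y_C$ is an $H_C$-torsor over $\mathcal Z_\xi$.

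Each $\zeta\in\mathcal Z_\xi(k)$ lifts to $\mathcal Y_C(k)$ for exactly one $C=C(\zeta)$. If $\mathcal Y_C(k)$ is nonempty, then $G_C$ is isotropic, and hence split.

**Lemma 4.5.** *Let $\zeta\in\mathcal Z(\mathbb Q_v)$ come from a matrix $M$ with separable determinant. Then $C(\zeta)$ is isotropic if and only if $\epsilon_v(M)=1$.*

**Proof.** Consider a single quadratic form $aX+bY-eZ$, with scalar coefficients. Multiplication by it maps $\xi U$ to $\xi U_3/\xi\Pi$. In the bases $a,b$ and $a^2,b^2$, this map has determinant $XY-Z^2$. So $XY-Z^2$ is a nonzero multiple of $m$.

Write $M=\sum\ell_iw_i^2$ in Galois-conjugate coordinates. Let $(v_1,v_2,v_3)$ be the coordinates of the first basis vector. Since $C(\zeta)$ is locally constant, we may assume that $v_1v_2v_3\ne0$.

The matrix $\mathbf Q$ is a bilinear form on the quotient by the first basis vector. We view a lift $(u_1,u_2)$ as a linear map from this quotient to $W_C$. Let $k_i$ be the images of the three coordinate vectors in the quotient, and put $\mathbf c_i=\mathbf x(k_i)\times\mathbf y(k_i)$. By (5), $\mathbf c_i\cdot\mathbf c_j$ is a fixed multiple of $m(\mathbf Q(k_i,k_j))$.

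For $i\ne j$, the form $\mathbf Q(k_i,k_j)=-v_iv_j\ell_i\ell_j$ divides $\det M$, so $\mathbf c_i\perp\mathbf c_j$. On the diagonal, with $g$ as in Definition 2.5,
$$m(\mathbf Q(k_1,k_1))=m\bigl(\ell_1(v_2^2\ell_2+v_3^2\ell_3)\bigr)=c\,(v_2v_3[\ell_2,\ell_3])^2\,g(\ell_1^\perp),$$
where $c$ is the same for all three indices. The element $[\ell_2,\ell_3]^2$ lies in $\mathbb Q_v^\times K_f^{\times2}$, and the Galois group permutes the vectors $\sqrt{\Delta(\xi)}\,\mathbf c_i$. Hence $C(\zeta)$ is similar to $\mathrm{Tr}(g(\lambda^\perp)w^2)$. $\square$

In particular, $\epsilon_v$ extends to a locally constant function on $\mathcal Z(\mathbb Q_v)$.

### 4.3. Local masses

We give $H_C(\mathbb Q_v)$ the measure defined by the twist of the standard invariant form. We give $\mathcal Y_C(\mathbb Q_v)$ the product of this with the measure on $\mathcal Z_\xi$. By Proposition 4.3, the result comes from a rational $G_C$-invariant form.

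Call a lattice in $W_C(\mathbb Q_p)$ **hyperspecial** if it is a scalar multiple of the trace zero part of a maximal order of octonions. For such a lattice $L$, let $\mathcal Y(L)$ be the set of pairs in $\mathcal Y_C(\mathbb Q_p)\cap L^2$ that are independent modulo $pL$.

**Proposition 4.6.** *Let $p\notin S_0$.*

*(a) Every $M\in V_\Pi(\mathbb Z_p)$ with separable determinant has sign $1$.*

*(b) Let $\xi\in U(\mathbb Z_p)$ with $j=v_p(\Delta(\xi))\le1$, and let $C$ be isotropic. There is a hyperspecial lattice $L$ such that every integral point of $\mathcal Z_\xi$ with separable determinant lifts to $\mathcal Y(L)$. If $H_L$ is the stabilizer of $L$ in $H_C(\mathbb Q_p)$, then*
$$\mathrm{Vol}\,\mathcal Y(L)=p^{-j}(1-p^{-2})(1-p^{-6}),\qquad \mathrm{Vol}\,H_L=(p+1)^{-j}(1-p^{-2}).$$

**Proof.** First let $j=0$. Take an integral point $\zeta$, and a lift of it to $\mathcal Y_{C(\zeta)}(\mathbb Q_p)$. By Lemma 4.2, $z$, $X$ and $Y$ are integral over $\mathbb Z_p^{\rm ur}$. So the vectors $\mathbf x_i,\mathbf y_i$ span an integral, Galois-stable module. This module lies in $C_0\otimes\mathbb Z_p^{\rm ur}$ for some maximal integral lattice $C_0\subset C(\zeta)$.

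Suppose that $C(\zeta)$ were anisotropic. Then the form on $C_0$ would have rank one modulo $p$. The $2\times2$ minors of the Gram matrix $\left(\begin{smallmatrix}X&-Z\\-Z&Y\end{smallmatrix}\right)$ would vanish modulo $p$. Hence so would $\det X$, $\det Y$, $D(X,Y)$ and $\det\mathbf Q$, contradicting primitivity.

So $C(\zeta)$ is isotropic, and $C_0$ is unimodular and unique up to $H_C(\mathbb Q_p)$. Take $L$ to be the unramified twist of $\mathbb Z_p\oplus C_0\oplus C_0$. The vectors $u_1,u_2$ are independent modulo $p$, again because $\det\mathbf Q\not\equiv0$. The volumes follow by counting points modulo $p$. This proves (b) for $j=0$. It also proves (a), by Lemmas 2.4(a) and 4.5.

Now let $j=1$. Then $q_\xi$ is a unit times $\ell_1\ell_2$, where $\ell_{1,2}=\lambda\pm\sqrt\pi\mu$. Here $\lambda,\mu$ is a basis of $U(\mathbb Z_p)$, and $\pi$ is a uniformizer of $\mathbb Z_p$. Let $\mathrm{ev}$ be the functional on $U_3/\Pi$ given by $\xi q\mapsto q(\ell_2^\perp)$. Choose an integral $e_1$ with $e_1(\xi^\perp)=1$. In the notation of Lemma 4.2,
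$$l_2=\frac{\mathrm{ev}(e_1\ell_2)}{\mathrm{ev}(\xi\ell_1^2)},\qquad e=e_1-\xi\,\mathrm{Tr}(c\ell_1),\qquad c=\frac{\mathrm{ev}(e_1\ell_1)}{\mathrm{ev}(\xi\ell_1^2)} .$$
The denominator has valuation one. The number $\mathrm{ev}(e_1\ell_2)$ is a unit, since otherwise $\lambda$ would divide all of $\Pi$ modulo $p$.

Elements of norm one in $\mathbb Q_p(\sqrt\pi)$ are cubes. So there is a normal form with $\alpha_2=\bar\alpha_1$ and $v_p(\alpha_1)=-1$. Multiplying $\ell_1$ by a unit, and adjusting $\lambda$ and $\mu$, we may assume that $\alpha_1=l_2=1/\pi$.

Since $c-l_2\in\pi^{-1/2}\mathbb Z_p[\sqrt\pi]$, the form $e_0=e+a+b$ is integral. In the integral basis $\xi\lambda,\xi\mu,e_0$ we have
$$\mathbf Q=\xi\lambda A+\xi\mu A'-e_0Z,\qquad A=\frac{X+Y+2Z}\pi,\qquad A'=\frac{X-Y}{\sqrt\pi}.$$

The rational points of $W_C$ are those with $z\in\mathbb Q_p$ and $\mathbf y=\bar{\mathbf x}$. Identify $C$ with the pure part of the split quaternion algebra, and use the coordinates
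$$\mathbf c=(\mathbf x-\mathbf y)/\sqrt\pi,\qquad\mathbf b=2z+\mathbf x+\mathbf y .$$
Direct substitution gives
$$\frac{z^2+\mathbf x\cdot\mathbf y}{\pi}=\frac14\Bigl(\frac{\mathbf b\bar{\mathbf b}}\pi-\mathbf c\cdot\mathbf c\Bigr),\qquad\frac{u\times u'}{\sqrt\pi}=\frac12\Bigl(\mathbf c\times\mathbf c'-\frac{\mathrm{Im}(\mathbf b\bar{\mathbf b}')}{\pi},\ \ \mathbf c'\mathbf b-\mathbf c\mathbf b'\Bigr).\tag{6}$$
Let $\mathcal O$ be a maximal quaternion order, and $I$ a left ideal of reduced norm $p$. Put
$$L=\{(\mathbf c,\mathbf b):\mathbf c\in\mathcal O\cap C,\ \mathbf b\in I\}.$$
This lattice is self-dual and closed under the product in (6), so it is hyperspecial. The group $H_C(\mathbb Q_p)$ acts transitively on the pairs $(\mathcal O,I)$, and $H_L$ is an Iwahori subgroup.

By (a), an integral point lifts to $\mathcal Y_C(\mathbb Q_p)$. The inner products among the vectors $\mathbf c_i$ and $\mathrm{Im}\,\mathbf b_i$ are the entries of $A$, $A'$ and $\pi A-4Z$. These are integral, so the $\mathbf c_i$ and $\mathbf b_i$ lie in some $\mathcal O\cong M_2(\mathbb Z_p)$.

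By (6), we have $\mathbf b_i\bar{\mathbf b}_k\in p\mathcal O$ for all $i,k$. So $\mathbf b_1$ and $\mathbf b_2$ have a common kernel modulo $p$, and they lie in some $I$. Independence modulo $pL$ follows as before.

It remains to compute the volume of $\mathcal Y(L)$. Up to units, the change from $(X,Y)$ to $(A,A')$ has Jacobian $\pi^{-9/2}$. The basis $a^2/\xi,\,b^2/\xi$ of $U_3/\Pi$ has determinant $\pi^{-5/2}$ with respect to an integral basis. So the measure on $\mathcal Z_\xi$ is $|\pi|^{-2}$ times the Leray measure of (4). By (6), the lattice $\pi^{-1/2}L$ becomes $G$-conjugate to the standard lattice over $\mathbb Q_p(\sqrt\pi)$. This contributes a factor $|\sqrt\pi|^6$. The product of the two factors is $1/p$. $\square$

### 4.4. Equidistribution and the proof of Theorem 4.1

We use the following case of the theorem of Gorodnik and Oh on adelic periods. It rests on the work of Ratner, Dani–Margulis, Mozes–Shah and Tomanov.

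**Theorem 4.7 ([GO]).** *Let $G$ be a split, simply connected, almost simple group over $\mathbb Q$. Let $H_n\subset G$ be $\mathbb Q$-forms of $\mathrm{SO}_3$ with finite centralizers, all isotropic over one fixed $\mathbb Q_p$. Suppose that no proper connected $\mathbb Q$-subgroup of $G$ contains $G(\mathbb Q)$-conjugates of infinitely many $H_n$. Then, for arbitrary $g_n\in G(\mathbb A)$, the invariant probability measures on $H_n(\mathbb Q)\backslash H_n(\mathbb A)g_n$ converge to the invariant probability measure on $G(\mathbb Q)\backslash G(\mathbb A)$.*

The result in [GO] concerns orbits of the simply connected cover of $H_n$. Since $g_n$ is arbitrary, the statement above follows by averaging.

**Lemma 4.8.** *Let $\xi_n$ be good, with the $\Delta(\xi_n)$ in distinct square classes. Let $C_n$ be isotropic outside $S$, with $G_{C_n}$ split. Then the subgroups $H_{C_n}$ satisfy the hypotheses of Theorem 4.7.*

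**Proof.** As a representation of $H$, the space $W$ is the sum of an anisotropic line and two copies of $C$. So $H$ preserves no isotropic line and no plane, and it lies in no proper parabolic subgroup. Its centralizer is therefore finite, and every connected group containing it is semisimple. By Dynkin's classification, a proper such group is geometrically $H$, $\mathrm{SL}_3$ or $\mathrm{SO}_4$.

In the first two cases, the group fixes the line fixed by $H_{C_n}$. The orthogonal complement of this line has discriminant $\pm\Delta(\xi_n)$ modulo squares. So a given group occurs for only finitely many $n$.

A form of $\mathrm{SO}_4$ preserves a rational three-dimensional subspace that is closed under $\times$. The three-dimensional $H$-stable subspaces are $\{(0,\alpha\mathbf c,\beta\mathbf c):\mathbf c\in C\}$. Such a subspace is closed under $\times$ only if $\alpha^3=-\beta^3$. The three solutions are permuted transitively by $S_3$, so none is rational when $\xi_n$ is good. $\square$

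**Proof of Theorem 4.1.** It suffices to treat sequences along which $T\to\infty$, $\xi/T$ converges in $U(\mathbb R)$, and $\xi$ converges in $U(\mathbb Q_p)$ for each $p\in S$. We may assume that $\Delta\neq0$ at each limit, and that the $\Delta(\xi)$ lie in distinct square classes.

By Proposition 4.6(a), the space $C(\zeta)$ is isotropic outside $S$. Such spaces of determinant $1$ correspond to the systems of signs $(e_v)_{v\in S}$ with product $1$. Fix one of them, and the corresponding $C$. We may assume that $\mathcal Y_C(\mathbb Q)$ is nonempty, since otherwise $C$ contributes nothing.

The torsor of normal forms is locally trivial in $\xi$ in the $v$-adic topology. So for $v\in S$ we may identify all the spaces $\mathcal Y_C(\mathbb Q_v)$ in the sequence with a fixed one. Under this identification the functions $\phi_v$ converge. So do the measures, after a factor $T^4$ is removed at $\infty$.

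Choose functions $\Phi_v\geq0$ on $\mathcal Y_C(\mathbb Q_v)$ whose integrals along the $H_C$-orbits equal $\phi_v$ on the set $\epsilon_v=e_v$. We may take them to converge uniformly, with a common compact support. For $p\notin S$, let $\Phi_p$ be the characteristic function of $\mathcal Y(L_p)$, with $L_p$ as in Proposition 4.6. At almost all $p$, we take $L_p$ from a global lattice. Put
$$\Phi=\prod_v\Phi_v,\qquad h_0=\prod_{p\notin S}\mathrm{Vol}\,H_{L_p},\qquad \mathcal E(g)=\sum_{\mathbf u\in\mathcal Y_C(\mathbb Q)}\Phi(g^{-1}\mathbf u).$$
By unfolding, the contribution of $C$ to the sum in the theorem is at most
$$h_0^{-1}\int_{H_C(\mathbb Q)\backslash H_C(\mathbb A)}\mathcal E(h)\,dh.\tag{7}$$

Identify $(W_C,\mathcal Y_C)$ with the split pair $(W,\mathcal Y)$ over $\mathbb Q$. The automorphism group of this pair is $\mathbb G_m\times G$, and it acts transitively on hyperspecial lattices. So, after passing to a subsequence, $\Phi$ is obtained from a convergent sequence of functions by applying three things: an element of $G(\mathbb A)$, a rational scalar, and a positive real scalar $t$. The rational scalar does not change $\mathcal E$.

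The Tamagawa measure does not depend on the choice of rational form. Comparing volumes by Proposition 4.6 therefore gives
$$t^6\asymp T^4\prod_{p\mid\Delta(\xi),\ p\notin S}p^{-1}\asymp1 .$$
So, along a further subsequence, the functions $\mathcal E$ are right translates of a uniformly convergent sequence. The members of that sequence are supported in one compact subset of $G(\mathbb Q)\backslash G(\mathbb A)$. This is because the stabilizer of a point of $\mathcal Y$ is unipotent, and so has compact adelic quotient.

We may now apply Theorem 4.7. The Tamagawa number of $H_C$ is $2$, while those of $G$ and of the stabilizer are $1$. Thus (7) equals
$$2h_0^{-1}\Bigl(\int_{\mathcal Y_C(\mathbb A)}\Phi+o(1)\Bigr)\le T^4\prod_{\substack{p\mid\Delta(\xi)\\p\notin S}}\Bigl(1+\frac1p\Bigr)\Bigl(2\prod_{v\in S}\int_{\epsilon_v=e_v}\phi_v+o(1)\Bigr).$$
Summing over the signs with product $1$ gives the theorem. $\square$

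## 5. Proofs of the main theorems

We use the following estimate of Greaves [G]. For a separable binary quartic form, the set of integer points at which its value is divisible by $p^2$ for some $p>K$ has upper density tending to $0$ as $K\to\infty$.

### 5.1. Proof of Theorem 2.7

Let $S$ consist of $\infty$ and the primes up to $K$. We take $K$ so large that $S\supset S_0$ and the local conditions outside $S$ have integral representatives. Fix $\eta>0$. We count the pairs $(f,\delta)$ with $f$ as in the theorem and $1\neq\delta\in\mathrm{Sel}(f)$.

*Step 1: local test functions.* For $v\in S$, Lemma 2.4(c) gives a compact set $\mathcal K_v\subset V_\Pi(\mathbb Q_v)$ that meets every orbit allowed by the Selmer structure. We construct compactly supported functions $\phi_v\geq0$ on $\mathcal Z(\mathbb Q_v)$ and $0\le\psi_v\le1$ on $N\backslash\mathrm{SL}_3(\mathbb Q_v)$ with two properties:

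(i) $\int\psi_v(h)\phi_v(h\cdot M)\,dh\ge1$ for every allowed $M\in\mathcal K_v$;

(ii) $\int\phi_v$ and $\int\epsilon_v\phi_v$ are within $\eta$ of $\mu_v$ and $\mu_v^\epsilon$, respectively.

By Lemma 2.4(a) and compactness, some pair of functions satisfies (i) on all of $\mathcal K_v$. Multiply this $\phi_v$ by a cutoff in $f$ that equals $1$ near $\mathrm{Disc}\,f=0$. Its integral can thereby be made as small as we wish.

The remaining $f$ form a compact set of separable forms. Over this set, the orbits are proper and admit continuous local sections. A partition of unity gives a function whose orbital integrals are at least $1$ on the allowed orbits, and approximate the characteristic function of those orbits. By (2), the sum of the two functions has the required properties, once $\psi_v$ is enlarged.

*Step 2: removing the cusp.* By strong approximation, each pair has a rational representative of the form $M=g\cdot M^{\rm loc}$ with $g\in\mathrm{SL}_3(\mathbb R)\times\mathrm{SL}_3(\widehat{\mathbb Z})$. Here $M^{\rm loc}$ lies in $T\mathcal K_\infty$ at $\infty$, in $\mathcal K_p$ for $p\in S$, and in $V_\Pi(\mathbb Z_p)$ for $p\notin S$. The denominators of $M$ are bounded.

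The upper left minor of $M$ is $O(T^2|w|^2)$, where $w$ is the cross product of the first two rows of $g_\infty$. Acting by $\mathrm{SL}_3(\mathbb Z)$, we may take $w$ to be a shortest vector of the dual lattice. By Mahler's criterion and Proposition 3.1, the image of $g$ in $\mathrm{SL}_3(\mathbb Q)\backslash\mathrm{SL}_3(\mathbb A)$ lies in a fixed compact set $\mathcal C$ for all but $(\eta+o(1))T^6$ pairs.

*Step 3: from orbits to points of $\mathcal Z$.* Let $a_r=\mathrm{diag}(r^{-1},r^{1/2},r^{1/2})\in\mathrm{SL}_3(\mathbb R)$. Let $\Psi$ be continuous and compactly supported on $N(\mathbb A)\backslash\mathrm{SL}_3(\mathbb A)$. The equidistribution of expanding horospheres (see [EM]) gives
$$r^{-3}\sum_{\gamma\in N(\mathbb Q)\backslash\mathrm{SL}_3(\mathbb Q)}\Psi(a_r\gamma g)\longrightarrow\int\Psi\qquad(r\to\infty).$$
The convergence is uniform for $g\in\mathcal C$, and for $\Psi$ in a bounded equicontinuous family with a common compact support.

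We apply this to the functions appearing in (i), taking the characteristic function of $N(\mathbb Q_p)\mathrm{SL}_3(\mathbb Z_p)$ at each $p\notin S$. Fix a large $r$, and replace $\phi_\infty$ by $r^{-3}\phi_\infty\circ a_r$. This does not change the integrals in (ii).

Consider the sum
$$\Sigma=\sum_\zeta\phi_\infty(\zeta/T)\prod_{p\in S}\phi_p(\zeta)$$
over the points $\zeta\in\mathcal Z(\mathbb Q)$ that are integral outside $S$ and have separable determinant. The group $J_f(\mathbb Q)$ is trivial for irreducible $f$. So each remaining pair contributes at least
$$(1-\eta)\prod_{p\notin S}\mathrm{Vol}\,\mathrm{SL}_3(\mathbb Z_p)\tag{8}$$
to $\Sigma$. Since $N(\mathbb Q)\backslash N(\mathbb A)$ is compact, the terms that give this contribution come from representatives with bounded denominators and $|M|\ll T$.

*Step 4: removing the bad slices.* Using Proposition 3.1, choose $\kappa$ so that at most $(\eta+o(1))T^6$ pairs have such a representative with $|F(Q_0)|\le\kappa T^8$.

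Next choose a large finite set $S'\supset S$, and then a large integer $k$. Call $\xi$ **bad** if one of the following holds:

- it is not good with respect to $S'$;
- the sum of $1/p$ over the primes $p\notin S'$ dividing $\Delta(\xi)$ exceeds $\eta$;
- $p^k\mid\Delta(\xi)$ for some $p\in S'\setminus S$.

By Greaves's estimate, Lemma 4.2 and Markov's inequality, the bad $\xi$ have arbitrarily small upper density. By Proposition 3.2, we can arrange that they affect at most $(\eta+o(1))T^6$ further pairs.

*Step 5: summing over the slices.* We apply Theorem 4.1 with the set $S'$. For $p\in S'\setminus S$, let $\phi_p$ be the characteristic function of the integral points with $p^k\nmid\Delta(\xi)$. Then $\epsilon_p=1$ on its support by Proposition 4.6(a), and $\int\phi_p\le1+O(p^{-2})$ by Lemma 2.4(b).

The integrals in Theorem 4.1 are continuous, compactly supported functions of $\xi$. So the sum over $\xi$ is a Riemann sum. The slices that are not bad therefore contribute to $\Sigma$ at most
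$$e^\eta\bigl(1+O(1/K)\bigr)\,T^6\Bigl(\prod_{v\in S}\int_{\mathcal Z}\phi_v+\prod_{v\in S}\int_{\mathcal Z}\epsilon_v\phi_v+o(1)\Bigr).$$
We divide by (8) and add back the discarded pairs. Letting $T\to\infty$, then $\eta\to0$, and then $K\to\infty$ proves the theorem. $\square$

### 5.2. Deduction of Theorem 3 and Corollary 4

Let $\Omega_p$ be the set of maximal forms in $\Pi(\mathbb Z_p)$. For $p\notin S_0$ this is the set where $p^2\nmid\mathrm{Disc}\,f$. Let $\mathcal L_p(f)$ consist of the classes $\delta$ for which $K_f(\sqrt\delta)$ is unramified. Let $\Omega_\infty$ be the part of the shell $\frac12\le|f|\le1$ on which the discriminant has the required sign.

By class field theory, $\mathrm{Sel}(f)$ has the same order as $\mathrm{Cl}_2(K_f)$ when $\mathcal L_\infty$ is trivial. It has the same order as the 2-torsion in the narrow class group when $\mathcal L_\infty$ is the whole group. The condition on $N\delta$ is automatic, because $\mathbb Q$ has no quadratic extension unramified at all primes.

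For odd $p$, we may assume that $f(1,0)$ is a unit. Then the ring of integers is $\mathcal O=\mathbb Z_p[\theta]$, and its different is $(f'(\theta))$. The classes in $\mathcal L_p(f)$ are represented by units, so (1) gives integral representatives. We therefore have a Selmer structure.

For every $p$, we have $|\mathcal L_p(f)|=|J_f(\mathbb Q_p)|=2^{r-1}$, where $r$ is the number of primes above $p$. Hence $\mu_p=\mathrm{Vol}\,\Omega_p$.

We claim that $|\mu_p^\epsilon|\le\rho_p\mu_p$ for odd $p$. Choose $g$ so that $f,g$ is a basis of $\Pi(\mathbb Z_p)$. Then $\mathfrak g_f=(g(\theta,1))$; let $\mathfrak r$ be its squarefree part. The form in Definition 2.5 is similar to
$$\mathrm{Tr}\bigl(\delta\, g(\theta,1)w^2/f'(\theta)\bigr).$$
This has a Jordan splitting $q_0\perp pq_1$, in which $q_1$ has rank $\dim_{\mathbb F_p}\mathcal O/\mathfrak r$. As $\delta$ varies, the total determinant is unchanged modulo squares, while $\det q_1$ is multiplied by $N_{\mathcal O/\mathfrak r}(\delta)$.

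The form is isotropic exactly when its constituent of rank at least two is isotropic. So the sign varies by the quadratic character of $N_{\mathcal O/\mathfrak r}(\delta)$. This character is trivial on the units of square norm only if $\mathfrak r$ or $p\mathfrak r$ is a square. For all other $f$ the signs sum to zero, which proves the claim.

At the real place, $\mu_\infty/\mathrm{Vol}\,\Omega_\infty$ equals $\frac14$, $\frac12$ and $1$ in cases (a), (b) and (c) respectively. In case (c), exactly one of the four classes gives a definite form, so $\mu_\infty^\epsilon=\frac12\mathrm{Vol}\,\Omega_\infty$.

By Greaves's estimate and Hilbert's irreducibility theorem, the number of forms being averaged over is asymptotic to $T^6\prod_v\mathrm{Vol}\,\Omega_v$. Theorem 2.7, summed over dyadic shells, now gives Theorem 3.

Corollary 4 follows, because a field with even class number has $|\mathrm{Cl}_2(K)|\ge2$. $\square$

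### 5.3. Deduction of Theorems 5 and 6

Let $E$ be as in Theorem 6. Its nonzero 2-torsion points form a triple cover of the line, simply branched at the four singular fibres.

This cover is geometrically connected. Indeed, the component groups have odd order, so a section of order $2$ would meet every identity component. That is impossible for a nonzero torsion section.

The cover therefore has genus zero. It carries a rational divisor of odd degree, so it is $\mathbb P^1$ over $\mathbb Q$. It thus defines a simple pencil $\Pi$, with $J_f\cong E_t[2]$ for the member $f$ lying over $t$.

Let $\Omega_p$ be the set of primitive forms, and let $\mathcal L_v(f)$ be the image of $E_t(\mathbb Q_v)/2E_t(\mathbb Q_v)$.

**Lemma 5.1.** *For all large $p$, every class in $\mathcal L_p(f)$ has an integral representative.*

**Proof.** We may assume that $f(1,0)$ is a unit. Put $k=v_p(\mathrm{Disc}\,f)$. If $k=0$, the reduction is good and the classes are represented by units, so (1) applies.

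Let $k>0$. Then $K_f=\mathbb Q_p\times K'$, where $K'$ is the quadratic algebra belonging to the double root modulo $p$. The curve has a model $y^2=(x-e)(x-\bar e)(x-e_3)$ with $e\in K'$. Here $e-e_3$ is a unit, and $n=v_p((e-\bar e)^2)$ is an odd multiple of $k$. The component in $K'$ of the class of a point is $\delta'=x-e$.

It suffices to find a $\theta$-stable lattice in $K'$ that is self-dual for $\mathrm{Tr}(\delta'w^2/f'(\theta))$. The determinant then forces the remaining entry of (1) to be integral. In $K'$, we have $f'(\theta)\in(\theta-\bar\theta)\mathbb Z_p^\times K'^{\times2}$.

Suppose that $N\delta'$ is a square. Then, modulo squares, $\delta'$ is an element of $\mathbb Q_p$ of valuation $0$ or $1$. If $k=1$, we may take valuation $0$. For valuation $0$, use the lattice $\mathbb Z_p[\theta]$. For valuation $1$, use $\mathbb Z_p[(\theta-\bar\theta)/p]$.

Suppose that $N\delta'$ is not a square. Then $x$ is no farther from $e$ and $\bar e$ than they are from each other. So the smaller of the valuations of $x-e$ and $x-\bar e$ is $n/2$. Also $x-e_3$ is a unit, so $N\delta'$ has even valuation.

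It follows that $n$ and $k$ are even, and that $K'$ is unramified. Both valuations of $\delta'$ are congruent to $n/2$, and hence to $k/2$, modulo $2$. So $\delta'/f'(\theta)$ generates the square of a fractional ideal of the maximal order. The inverse of that ideal is the required lattice. $\square$

The ratio $|E_t(\mathbb Q_v)/2E_t(\mathbb Q_v)|\,/\,|E_t[2](\mathbb Q_v)|$ equals $2$ at $v=2$, equals $\frac12$ at $v=\infty$, and equals $1$ elsewhere. Also $|\mu_v^\epsilon|\le\mu_v$. So Theorem 2.7 bounds the average of $|\mathrm{Sel}_2(E_t)|-1$ over irreducible $f$ by $2$.

There are $O(X^{2/3})$ reducible primitive $f$ with $|f|\le X$. For each of them, descent by a 2-isogeny gives $|\mathrm{Sel}_2(E_t)|\ll X^\varepsilon$. They are therefore negligible, and Theorem 6 follows. The argument allows any region $\Omega_\infty$ and any finite set of congruence conditions.

Finally, every elliptic curve over $\mathbb Q$ with a point of order $5$ occurs for exactly two values of $t$ in the family
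$$y^2+(1-t)xy-ty=x^3-tx^2 .$$
Its discriminant is $t^5(t^2-11t-1)$, so its singular fibres have types $I_5,I_5,I_1,I_1$. The invariants $c_4$ and $c_6$ are coprime binary forms in the numerator and denominator of $t$. The rescaling needed to reach a minimal model depends only on a congruence class to a fixed modulus.

Ordering by height therefore amounts to dilating a fixed bounded region in each of finitely many congruence classes. So the average size of the 2-Selmer group is at most $3$. A curve of rank $r$ satisfies $2r\le2^r\le|\mathrm{Sel}_2|$, and this completes the proof of Theorem 5. $\square$

## References

[ABS] L. Alpöge, M. Bhargava and A. Shnidman, *Integers expressible as the sum of two rational cubes*, arXiv:2210.10730.

[B] M. Bhargava, *The density of discriminants of quartic rings and fields*, Ann. of Math. 162 (2005).

[BH] M. Bhargava and W. Ho, *On average sizes of Selmer groups and ranks in families of elliptic curves having marked points*, arXiv:2207.03309.

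[BHB] T. D. Browning and D. R. Heath-Brown, *Counting rational points on quadric surfaces*, Discrete Analysis (2018).

[BHS] M. Bhargava, J. Hanke and A. Shankar, *The mean number of 2-torsion elements in the class groups of n-monogenized cubic fields*, arXiv preprint (2020).

[BS] M. Bhargava and A. Shankar, *Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves*, Ann. of Math. 181 (2015).

[CJ] P. J. Cho and K. Jeong, *Average analytic rank of elliptic curves with prescribed torsion*, arXiv:2005.06862.

[CM] H. Cohen and J. Martinet, *Étude heuristique des groupes de classes des corps de nombres*, J. reine angew. Math. 404 (1990).

[CV] S. Chan and M. Verzobio, *Selmer groups of families of elliptic curves with an ℓ-isogeny*, arXiv:2508.21406.

[EM] A. Eskin and C. McMullen, *Mixing, counting, and equidistribution in Lie groups*, Duke Math. J. 71 (1993).

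[G] G. Greaves, *Power-free values of binary forms*, Quart. J. Math. 43 (1992).

[GO] A. Gorodnik and H. Oh, *Rational points on homogeneous varieties and equidistribution of adelic periods*, Geom. Funct. Anal. 21 (2011).

[HB] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).

[KPS] P. Koymans, C. Pagano and E. Sofos, *Elliptic fibrations and $3\cdot2^k$*, arXiv:2409.02080.

[KS] P. Koymans and A. Smith, *Tamagawa ratios and unbounded Selmer moments*, arXiv:2606.31649.

[NT] M. Nair and G. Tenenbaum, *Short sums of certain arithmetic functions*, Acta Math. 180 (1998).

[PR] B. Poonen and E. Rains, *Random maximal isotropic subspaces and Selmer groups*, J. Amer. Math. Soc. 25 (2012).
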